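\documentclass[12pt]{article}

\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newenvironment{pf}{\noindent {\bf Proof:}}{\hfill $\Box$ \medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{\bf A sharp reverse Minkowski theorem for the moments of the Gaussian mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be a stable lattice of rank $n$ with theta function $\theta_L$. Regev and Stephens-Davidowitz have asked whether $\theta_L(y)^{1/n} \leq \theta_{\Z}(y)$ for all $y>0$. We prove that this inequality holds, in every rank and with no loss, after integration against $y^{g/2}dy$ for any positive integer $g$. The proof rests on a sharp inequality between the variance of a discrete Gaussian vector and the $n$th roots of its divisibility probabilities.
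\end{abstract}
\noindent
MSC 11H06, 11F27, 60E15

\section{Introduction}
Minkowski's theorem produces many short vectors in a lattice that has a dense sublattice. A converse was conjectured by Dadush and proved by Regev and Stephens-Davidowitz \cite{RS2}, who went on to ask for its exact form: among the lattices without dense sublattices, does $\Z^n$ have the largest Gaussian mass? The question is open even for integral lattices (\cite{RS3}, \cite{K2}). In this paper we show that $\Z^n$ is indeed extremal, in all ranks, for an infinite family of averages of the Gaussian mass over the scale. We begin with the notation needed to say this precisely.

\bigskip
Let $L \subseteq \R^n$ be a lattice of rank $n$. The covolume of a sublattice $M$ in its real span is denoted by $\det M$, with $\det 0 = 1$. We call $L$ \emph{weakly stable} if $\det M \geq 1$ for every sublattice $M$, and \emph{stable} if in addition $\det L = 1$. Every integral lattice is weakly stable. For $y>0$ set
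\begin{eqnarray*}
\theta_L(y) = \sum_{v \in L} e^{-\pi y |v|^2}, \ \ \ u_L(y) = \theta_L(y)^{1/n}.
\end{eqnarray*}
The question of Regev and Stephens-Davidowitz is whether
\begin{eqnarray}\label{conj}
u_L(y) \leq \theta_{\Z}(y)
\end{eqnarray}
for all stable $L$ and all $y>0$.

\medskip
It is shown in \cite{RS2} that $\theta_L(y) \leq 3/2$ for $y \geq 100(\log n+2)^2$, and that (\ref{conj}) holds when $y$ or $1/y$ is large in terms of $n$. Letwin, Reis and Rothvoss \cite{LRR} have recently found another approach to the reverse Minkowski theorem, whose bounds involve universal constants. As for exact results, Kominers has proved (\ref{conj}) for integral unimodular lattices of rank at most $32$ \cite{K1} and for the lattices attached to binary self-dual codes \cite{K2}; see also \cite{SDS}. Closest to our work is the theorem of Eisenberg, Regev and Stephens-Davidowitz \cite{ERS} that $\Z^n$ maximizes the Epstein zeta function $\sum |v|^{-2s}$, i.e., the Mellin transform of $\theta_L-1$, when $s>n$.

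\medskip
Our main result concerns the Mellin transform of $u_L-1$, and the range of $s$ does not depend on $n$.

\medskip
\noindent
{\bf Theorem 1} Let $L$ be a weakly stable lattice of any rank. Then for $s = 3/2, 2, 5/2, 3, \hdots$ we have
\begin{eqnarray}\label{main}
\frac{\pi^s}{\Gamma(s)} \int_0^{\infty} (u_L(y)-1)\, y^{s-1} dy \ \leq \ 2\zeta(2s).
\end{eqnarray}
Equality holds for $L = \Z^n$.

\bigskip
Thus (\ref{conj}) is true after integration against $y^{g/2}dy$ for every $g \geq 1$. We emphasize that we do \emph{not} prove (\ref{conj}) for individual values of $y$. Still, the averages see every scale. For $L = \Z^n$ and large $s$ the integrand in (\ref{main}) is concentrated near $y = s/\pi$. Since $u_L$ is decreasing, (\ref{main}) implies
\begin{eqnarray*}
u_L(y) - 1 \leq 2\zeta(2s)\Gamma(s+1)(\pi y)^{-s},
\end{eqnarray*}
and taking $s$ near $\pi y$ gives $u_L(y)-1 = O(y^{1/2}e^{-\pi y})$ for $y \geq 1$, with an absolute constant and the same exponent as for $\Z$.

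\bigskip
Theorem 1 is deduced from an inequality for random lattice vectors. The \emph{discrete Gaussian} on a Euclidean lattice $\Lambda$ is the random vector $X \in \Lambda$ with $\Pb(X = v)$ proportional to $e^{-\pi |v|^2}$. By a \emph{Gaussian vector in $L$} we mean a random vector $x = \varphi(X)$, where $\Lambda$ is any Euclidean lattice and $\varphi: \Lambda \rightarrow L$ is any homomorphism of groups. No relation between the two metrics is assumed. Let
\begin{eqnarray*}
J_2(c) = c^2 \sum_{d | c} \mu(d) d^{-2}
\end{eqnarray*}
be Jordan's totient, the number of points of order $c$ on the elliptic curve $\T = \C/\Z[i]$. We write $a_+ = \max(a, 0)$.

\medskip
\noindent
{\bf Theorem 2} Let $x$ be a Gaussian vector in a weakly stable lattice $L$ of rank $n$. Suppose that $0<q\leq 1$ and that
\begin{eqnarray}\label{hyp}
\Pb(x \in M) \leq q^{\, n - \rk M} \ \ \mbox{for all sublattices $M \subseteq L$}.
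\end{eqnarray}
Then
\begin{eqnarray}\label{basic}
\sum_{c \geq 1} J_2(c) \left( \Pb(x \in cL)^{1/n} - q \right)_+ \ \leq \ \frac{1}{n}\, \E |x|^2.
\end{eqnarray}

\bigskip
Suppose that $L = \Z^n$, that the coordinates of $x$ are independent and identically distributed, and that $q = \Pb(x_1=0)$. Then (\ref{basic}) is an equality, because $\sum_{c | k} J_2(c) = k^2$. The term $c=1$ alone leads to the following form of Chebyshev's inequality.

\medskip
\noindent
{\bf Theorem 3} Let $x$ be a Gaussian vector in a weakly stable lattice of rank $n$. If the covariance matrix of $x$ is at most $\sigma I$ with $\sigma \leq 1$, then
\begin{eqnarray*}
\Pb(x=0) \geq (1-\sigma)^n.
\end{eqnarray*}

\bigskip
The proof of Theorem 2 resembles that of a valence formula. We construct a function $\ell$ on $\T$ whose Laplacian is bounded above in terms of the variance of $x$, and which develops logarithmic poles at the torsion points. The left side of (\ref{basic}) counts these poles. The number $\ell(z)$ is obtained by integrating the $n$th root of a heat kernel along a path of Hermitian matrices. Because $L$ has no symmetry in general, the path cannot be taken to be a straight line, and we let it solve a differential equation. Stability enters only when we estimate $\ell$ at a non-torsion point.

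\medskip
The positivity that we need comes from replacing two independent discrete Gaussians by their sum and difference. This device is taken from Regev and Stephens-Davidowitz \cite{RS1}, and is a relative of Ginibre's method \cite{Gi}. That extremizing over auxiliary variables can preserve a one-sided bound on the Laplacian is familiar from Kiselman's minimum principle \cite{Ki}, although we argue by direct calculation.

\section{Preliminaries}
We keep the notation of Section 1. Inequalities between Hermitian matrices refer to the positive semidefinite order. Poisson summation gives the following standard facts. For a lattice $M$ of rank $m$, the function $y^{m/2}\theta_M(y)$ is nondecreasing and tends to $1/\det M$ as $y \rightarrow 0$. The characteristic function of a discrete Gaussian is positive. A periodized centered Gaussian attains its maximum at the origin.

\medskip
The first Lemma is well-known, and we include the proof for convenience.

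\begin{lemma}\label{lemmastable} The following hold: \\
(a) \ An orthogonal sum of stable lattices is stable. \\
(b) \ A weakly stable lattice is stable for some quadratic form which is less than or equal to the given one.
\end{lemma}
\begin{pf} A sublattice $M \subseteq L \oplus L'$ satisfies $\det M \geq \det (M \cap L) \det M'$, where $M'$ is its projection to $L'$. This gives (a).

For (b), consider the forms below the given one for which $L$ is weakly stable. They make up a compact set, so we may choose one for which $\det L$ is least. Suppose that $\det L>1$. Let $M$ have maximal rank among the sublattices of determinant $1$, so that $\rk M<n$. The inequality
\begin{eqnarray*}
\det(M+M') \det (M \cap M') \leq \det M \det M'
\end{eqnarray*}
(cf. \cite{Gr}) shows that every sublattice of determinant $1$ lies in the span of $M$. Only finitely many sublattices have determinant at most $2$. We can therefore contract $M^{\perp}$ slightly without losing weak stability, a contradiction.
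\end{pf}

\begin{lemma}\label{lemmauniform} Let $L$ be stable and $\delta>0$. For all small enough $y$, every sublattice $M \subseteq L$ satisfies $\theta_M(y) \leq (1+\delta) y^{-\rk M/2}$.
\end{lemma}
\begin{pf} Otherwise there are counterexamples $(M_j, y_j)$ with $y_j \rightarrow 0$. We may assume that the $M_j$ have a common rank $m$ and that their spans converge to a subspace $H$. A vector outside $H$ lies in only finitely many $M_j$. Hence for each fixed $y$,
\begin{eqnarray*}
\limsup_j y_j^{m/2}\theta_{M_j}(y_j) \leq \limsup_j y^{m/2}\theta_{M_j}(y) \leq y^{m/2}\theta_{L \cap H}(y).
\end{eqnarray*}
As $y \rightarrow 0$, the right side tends to $1/\det (L \cap H) \leq 1$ if $L \cap H$ has rank $m$, and to $0$ if not. This is a contradiction.
\end{pf}

Let $Y$ be the discrete Gaussian on a lattice $\Lambda$. For complex-valued linear forms $a, b, c, d$, evaluated at $Y$, the \emph{fourth cumulant} is
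\begin{eqnarray*}
\kappa(a, b, c, d) = \E\, abcd - \E\, ab \ \E\, cd - \E\, ac \ \E\, bd - \E\, ad \ \E\, bc.
\end{eqnarray*}
It is symmetric in all four arguments. We also regard it as a bilinear form on homogeneous quadratic polynomials, via $\kappa(ab, cd) = \kappa(a, b, c, d)$.

\begin{lemma}\label{lemmakappa} For linear forms $\beta_1, \hdots, \beta_n, \omega_1, \hdots, \omega_n$ we have
\begin{eqnarray*}
\kappa \Big( \sum_i \omega_i\beta_i, \ \sum_i \bar{\omega}_i \bar{\beta}_i \Big) \leq
\kappa \Big( \sum_i \beta_i \bar{\beta}_i, \ \sum_i \omega_i \bar{\omega}_i \Big).
\end{eqnarray*}
\end{lemma}
\begin{pf} We first show that $\kappa(P, \bar{P}) \geq 0$ for every quadratic $P$, following \cite{RS1}. It suffices to treat real $P$. Let $Y'$ be an independent copy of $Y$. Then $(Y+Y', Y-Y')$ ranges over the pairs $(v, w)$ of lattice vectors congruent modulo $2\Lambda$, with probability proportional to $e^{-\pi |v|^2/2}e^{-\pi |w|^2/2}$. Given their common class, $Y+Y'$ and $Y-Y'$ are therefore independent with the same law. So the covariance of $P(Y+Y')$ and $P(Y-Y')$ is the variance of a conditional expectation, and is nonnegative. On the other hand, $Y+Y'$ and $Y-Y'$ are uncorrelated and cumulants are additive, so this covariance equals $2\kappa(P, P)$.

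Now take $P_{ij} = \beta_i \bar{\omega}_j - \beta_j \bar{\omega}_i$. By the symmetry of $\kappa$, the sum $\sum_{i, j} \kappa(P_{ij}, \bar{P}_{ij})$ is twice the right side of the stated inequality minus twice the left side.
\end{pf}

For the rest of this Section $L$ is stable. Then $\mathcal{L} = L + iL \subseteq \C^n$ is a stable lattice for the inner product $\mbox{Re}\, w^*\xi$, by Lemma \ref{lemmastable}(a). Let $\mathcal{L}^{\vee}$ be its dual, and let $\mathcal{P}$ be the cone of positive definite Hermitian $n \times n$ matrices. For $T \in \mathcal{P}$, the \emph{heat kernel} is
\begin{eqnarray}
k_T(\xi) &=& \det(\pi T)^{-1} \sum_{\gamma \in \mathcal{L}} e^{-(\xi-\gamma)^*T^{-1}(\xi-\gamma)} \label{heat1} \\
&=& \sum_{w \in \mathcal{L}^{\vee}} e^{-\pi^2 w^*Tw} e^{\pi i (w^*\xi + \xi^*w)}. \label{heat2}
\end{eqnarray}
We call a complex subspace $H \subseteq \C^n$ \emph{rational} if it is spanned by $\mathcal{L} \cap H$.

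\begin{lemma}\label{lemmadegen} The following hold: \\
(a) \ There is a constant $C$ such that $k_T \leq C \prod_i \max(1, 1/t_i)$ for all $T \in \mathcal{P}$, where the $t_i$ are the eigenvalues of $T$. \\
(b) \ Let $T_j \in \mathcal{P}$ be a sequence for which $m$ eigenvalues tend to $\infty$ and the other $n-m$ tend to $0$. Suppose that the spans $H_j$ of the eigenvectors of the first kind converge to $H$. Let $\psi_j = k_{T_j}\prod \pi t_i$, the product being over the eigenvalues of the second kind. Then $\limsup_j \psi_j(\xi) \leq 1$ for every $\xi$. Moreover $\psi_j(\xi) \rightarrow 0$ unless $H$ is rational and $\xi \in \mathcal{L}+H$.
\end{lemma}
\begin{pf} Let $\delta, r>0$. For a subspace $H$ of dimension $m$ with orthogonal projection $\Pi$, set
\begin{eqnarray*}
\Psi_H(\xi) = (\pi r)^{-m} \sum_{\gamma \in \mathcal{L}} \exp \left( -\frac{|\Pi(\xi-\gamma)|^2}{r} - \frac{|(I-\Pi)(\xi-\gamma)|^2}{\delta} \right).
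\end{eqnarray*}
This is continuous in $(H, \xi)$, periodic in $\xi$, and at most $\Psi_H(0)$. Suppose that $T$ preserves $H$, with $T \geq r$ on $H$ and $T \leq \delta$ on $H^{\perp}$. In (\ref{heat1}) we write the Gaussian on $H$ as a convolution of Gaussians with covariances $r$ and $T-r$, and we replace $T$ by $\delta$ in the exponent on $H^{\perp}$. This gives
\begin{eqnarray}\label{conv}
k_T(\xi) \det (\pi T|_{H^{\perp}}) \leq \E\, \Psi_H(\xi - h)
\end{eqnarray}
for a certain centered normal vector $h \in H$. Part (a) follows by taking $\delta = r = 1$ and using the compactness of the Grassmannians.

In (b), the inequality (\ref{conv}) applies to $(T_j, H_j)$ for large $j$, with normal vectors $h_j$, and $\Psi_{H_j} \rightarrow \Psi_H$ uniformly. So for all $\delta$ and $r$,
\begin{eqnarray}\label{conv2}
\limsup_j \psi_j(\xi) \leq \limsup_j \E\, \Psi_H(\xi-h_j) \leq \Psi_H(0).
\end{eqnarray}
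Let $\delta \rightarrow 0$ and then $r \rightarrow \infty$. The right side tends to $1/\det(\mathcal{L} \cap H) \leq 1$ if $H$ is rational, and to $0$ otherwise.

It remains to treat the case that $H$ is rational and $\xi \notin \mathcal{L}+H$. Choose a real linear form $\chi$ with $\chi(\mathcal{L}+H) \subseteq \Z$ and $\chi(\xi) \notin \Z$. Take $r=1$, and for small $\eta>0$ let $U$ be the set where $\chi$ is within $\eta$ of $\Z$. As $\delta \rightarrow 0$, the function $\Psi_H$ stays bounded and tends to $0$ uniformly outside $U$. The density of a centered real normal variable modulo $1$ is bounded on compact sets avoiding $0$, uniformly in the variance. Hence $\Pb(\xi - h_j \in U) = O(\eta)$ uniformly in $j$. The first inequality in (\ref{conv2}) now yields $\limsup_j \psi_j(\xi) = O(\eta)$, and $\eta$ is arbitrary.
\end{pf}

\section{Proof of Theorem 2}
Decreasing the quadratic form on $L$ does not affect (\ref{hyp}) or the left side of (\ref{basic}), and it does not increase the right side. By Lemma \ref{lemmastable}(b) we may therefore assume that $L$ is stable. Set $\sigma = \E|x|^2/n$.

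\medskip
For $z \in \T$ and $T \in \mathcal{P}$ introduce
\begin{eqnarray*}
Z(z, T) = \E\, k_T(zx) = \sum_{w \in \mathcal{L}^{\vee}} c_w(z) e^{-\pi^2 w^*Tw}, \ \ \ \Phi = \log Z.
\end{eqnarray*}
The $c_w(z)$ are values of the characteristic function of $x$, so $0<c_w \leq 1$ and $c_0=1$. The derivative of $\Phi$ with respect to $T$ in the direction $U$ is $-\tr (DU)$, where
\begin{eqnarray*}
D = D(z, T) = \frac{\pi^2}{Z} \sum_w c_w(z) e^{-\pi^2 w^*Tw}\, ww^*.
\end{eqnarray*}
Fix $0< \epsilon<1$. There are constants $C_0, b>0$, depending on $\epsilon$ but not on $z$, such that whenever $T \geq tI$ with $t \geq \epsilon$ we have
\begin{eqnarray}\label{bounds}
1 \leq Z \leq C_0, \ \ \ Z - 1 \leq C_0e^{-bt}, \ \ \ 0 \leq D \leq C_0 e^{-bt} I.
\end{eqnarray}

\medskip
We consider paths $T(\tau)$, $0 \leq \tau \leq 1$, with derivative $B = \dot{T} \in \mathcal{P}$, and we write $A = B^{-1}$. Such a path is called a \emph{geodesic} (for $z$) if
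\begin{eqnarray}\label{ode}
T(0) = \epsilon I, \ \ \ \dot{A} = -D(z, T).
\end{eqnarray}

\begin{lemma}\label{lemmaode} Each $B(0) \in \mathcal{P}$ determines a unique geodesic, and the following hold: \\
(a) \ The number $\ell = (Z \det B)^{1/n}$ is independent of $\tau$. \\
(b) \ $B(0) \leq B(\tau) \leq C_0B(0)$. \\
(c) \ In a smooth family of geodesics with $z$ fixed, $n\, d \log \ell = \tr (A(1)\, dT(1))$.
\end{lemma}
\begin{pf} As long as the solution exists we have $\dot{\Phi} = -\tr (DB) = (\log \det A)^{\displaystyle \cdot}$, which is (a). Since $A$ is nonincreasing, the eigenvalues of $A(0)^{-1}A(\tau)$ are at most $1$. Their product is at least $1/C_0$, by (a) and (\ref{bounds}). This gives (b), and with it existence on all of $[0, 1]$.

For (c), write $n \log \ell = \int_0^1 (\log \det B + \Phi) d\tau$. If $U$ is the variation of $T$, the variation of the integrand is $\tr (A\dot{U} - DU)$, which is the derivative of $\tr (AU)$. Finally, $U(0)=0$.
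\end{pf}

The next result is the main calculation. Consider a smooth family of geodesics $T(\lambda, \tau)$ depending on a complex parameter $\lambda$ near $0$, where $z = z_0 + e\lambda$ and $e$ is $0$ or $1$. Subscripts $\lambda, \bar{\lambda}$ denote Wirtinger derivatives. Put
\begin{eqnarray*}
\Sigma = \Sigma(z, T) = Z^{-1}\, \E \left[ xx^t k_T(zx) \right] \geq 0.
\end{eqnarray*}

\begin{lemma}\label{lemmakey} There are a real function $\nu$ and a matrix function $R$ of $(\lambda, \tau)$ such that, with $K = RB + B_{\lambda}$,
\begin{eqnarray}\label{key}
\dot{\nu} \geq n (\log \ell)_{\lambda \bar{\lambda}} + \tr (AKAK^*), \ \ \ \tr (AK) = n (\log \ell)_{\lambda}.
\end{eqnarray}
At a point where $T_{\lambda} = 0$ we have $\nu = \tr A(e\Sigma + T_{\lambda \bar{\lambda}})$. If $e=0$ then $R = -T_{\lambda}D$.
\end{lemma}
\begin{pf} For $\eta \in \R^n$ and $\xi \in \C^n$ let
\begin{eqnarray*}
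F(\eta, \xi) = \E \left[ e^{\eta \cdot x} k_T(zx+\xi) \right].
\end{eqnarray*}
For a differential operator $P$ in $(\eta, \xi)$ with constant coefficients, write $\la P \ra = (PF)(0)/F(0)$. Recall that $x = \varphi(X)$ with $X \in \Lambda$. Let $Y$ be the discrete Gaussian on $\Lambda \oplus \mathcal{L}$ which gives the point $(v, \gamma)$ the weight
\begin{eqnarray*}
\exp \left( -\pi |v|^2 - (z\varphi(v)-\gamma)^*T^{-1}(z\varphi(v)-\gamma) \right).
\end{eqnarray*}
By (\ref{heat1}), $F/F(0)$ is the product of $e^{-\xi^*T^{-1}\xi}$ and the Laplace transform of $Y$, evaluated at a real-linear function of $(\eta, \xi)$. So $F$ is even, and the fourth derivatives of $\log F$ at $0$ are fourth cumulants of $Y$. Thus for first order operators we have
\begin{eqnarray}\label{wick}
\la abcd \ra - \la ab \ra \la cd \ra = \la ac \ra \la bd \ra + \la ad \ra \la bc \ra + \kappa(a, b, c, d),
\end{eqnarray}
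where $\kappa$ satisfies Lemma \ref{lemmakappa}.

\medskip
Let $\alpha$ be the column vector of operators $\partial/\partial \eta_j$, and $\omega$ the row vector of operators $\partial/\partial \xi_j$. Then $\partial F/\partial z = \omega \alpha F$, and by (\ref{heat2}) the derivative of $F$ with respect to $T$ in the direction $U$ is $\omega U \omega^* F$. Also $\la \alpha \alpha^* \ra = \Sigma$ and $\la \omega^* \omega \ra = -D$. Set
\begin{eqnarray*}
\beta = e\alpha + T_{\lambda} \omega^*.
\end{eqnarray*}
Along our family we then have
\begin{eqnarray*}
F_{\lambda} = \omega \beta F, \ \ \ F_{\bar{\lambda}} = \beta^* \omega^* F, \ \ \ \dot{F} = \omega B \omega^* F.
\end{eqnarray*}
Define matrices $Q, R, S$ and the function $\nu$ by
\begin{eqnarray*}
Q = \la \beta \beta^* \ra + T_{\lambda \bar{\lambda}}, \ \ R_{ij} = \la \beta_i \omega_j \ra, \ \
S_{ij} = \la \beta_i \bar{\omega}_j \ra, \ \ \nu = \tr (AQ).
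\end{eqnarray*}
The last two assertions of the Lemma are clear. Since $\Phi_{\lambda} = \la \omega \beta \ra = \tr R$, we obtain $\tr (AK) = (\Phi + \log \det B)_{\lambda} = n(\log \ell)_{\lambda}$.

\medskip
Differentiating $\la \omega \beta \ra$ with respect to $\bar{\lambda}$ and using (\ref{wick}), we find
\begin{eqnarray}\label{calc1}
\Phi_{\lambda \bar{\lambda}} = -\tr (DQ) + \kappa(\omega \beta, \beta^* \omega^*) + \tr (S\bar{S}).
\end{eqnarray}
Next we differentiate $\nu$ with respect to $\tau$. We use (\ref{ode}), (\ref{wick}) and $\dot{\beta} = B_{\lambda}\omega^*$. The result is
\begin{eqnarray}\label{calc2}
\dot{\nu} &=& -\tr (DQ) + \kappa(\beta^*A\beta, \omega B \omega^*) + \tr (AS\bar{B}S^*) \notag \\
&& + \ \tr A(RBR^* + B_{\lambda}R^* + RB_{\lambda}^* + B_{\lambda \bar{\lambda}}).
\end{eqnarray}
The first terms of (\ref{calc1}) and (\ref{calc2}) agree, which is the reason for the equation (\ref{ode}). The second term of (\ref{calc2}) is at least that of (\ref{calc1}), by Lemma \ref{lemmakappa} applied to $B^{-1/2}\beta$ and $\omega B^{1/2}$. The same holds for the third terms, since with $S' = B^{-1/2}S\bar{B}^{1/2}$ they are $\tr (S'S'^*)$ and $\tr (S'\bar{S}')$ respectively. Finally, because
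\begin{eqnarray*}
(\log \det B)_{\lambda \bar{\lambda}} = \tr (AB_{\lambda \bar{\lambda}}) - \tr (AB_{\lambda}AB_{\lambda}^*),
\end{eqnarray*}
the second line of (\ref{calc2}) equals $\tr (AKAK^*) + (\log \det B)_{\lambda \bar{\lambda}}$. The inequality in (\ref{key}) follows.
\end{pf}

\begin{lemma}\label{lemmabvp} For each $z \in \T$ and $\rho>\epsilon$ there is a unique geodesic with $T(1) = \rho I$. It depends smoothly on $(z, \rho)$, and its invariant $\ell = \ell(z)$ satisfies
\begin{eqnarray}\label{lower}
\ell(z) \geq \int_{\epsilon}^{\rho} Z(z, tI)^{1/n} dt.
\end{eqnarray}
\end{lemma}
\begin{pf} Fix $z$ and consider the map $\mathcal{P} \rightarrow \mathcal{P}$, $B(0) \mapsto T(1) - \epsilon I$. It is proper by Lemma \ref{lemmaode}(b). We assert that its differential is injective.

Suppose that the Hermitian matrix $V$ lies in the kernel at $B_0$. Apply Lemma \ref{lemmakey} with $e=0$ to the family with initial derivatives $B_0 + (\lambda + \bar{\lambda})V$. At $\lambda = 0$ the matrix $U = T_{\lambda}$ vanishes for $\tau = 0, 1$. So $\nu(0)=0$, and by Lemma \ref{lemmaode}(c),
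\begin{eqnarray*}
\nu(1) = \tr (A(1)T_{\lambda \bar{\lambda}}(1)) = n(\log \ell)_{\lambda \bar{\lambda}}.
\end{eqnarray*}
Integrating (\ref{key}) over $\tau$ now shows that $K = 0$, that is, $\dot{U} = UDB$. Since $U(0)=0$ we get $U=0$, and so $V = \dot{U}(0) = 0$.

A proper local diffeomorphism of the convex set $\mathcal{P}$ to itself is a diffeomorphism. This gives existence and uniqueness, and smoothness follows from the implicit function theorem. By Lemma \ref{lemmaode} and the arithmetic-geometric mean inequality,
\begin{eqnarray*}
\frac{\partial \ell}{\partial \rho} = \frac{1}{n} \tr (\ell A(1)) \geq \ell \det A(1)^{1/n} = Z(z, \rho I)^{1/n}.
\end{eqnarray*}
As $\ell>0$, this implies (\ref{lower}).
\end{pf}

From now on $\ell$ denotes the smooth function on $\T$ furnished by Lemma \ref{lemmabvp}. It depends on $\epsilon$ and $\rho$.

\begin{lemma}\label{lemmalap} Let $\sigma'>\sigma$. If $\rho$ is large enough in terms of $\epsilon$ and $\sigma'$, then $\ell_{z\bar{z}} \leq \sigma'$ on $\T$.
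\end{lemma}
\begin{pf} Apply Lemma \ref{lemmakey} with $e=1$. By the Cauchy-Schwarz inequality, $\tr (AKAK^*) \geq |\tr (AK)|^2/n$. So (\ref{key}) gives $\dot{\nu} \geq n\ell_{z\bar{z}}/\ell$. The endpoints of the geodesics do not depend on $z$, whence $\nu = \tr (A\Sigma) \geq 0$ for $\tau = 0, 1$. Therefore
\begin{eqnarray}\label{lap}
n\ell_{z\bar{z}} \leq \tr \left( \ell A(1)\, \Sigma(z, \rho I) \right).
\end{eqnarray}

Let $\rho \rightarrow \infty$. The estimates that follow are uniform in $z$. Since $k_{\rho I} \rightarrow 1$ uniformly, $\Sigma(z, \rho I) \rightarrow \E\, xx^t$. Since $\int_0^1 B\, d\tau = (\rho - \epsilon)I$, Lemma \ref{lemmaode}(b) shows that all eigenvalues of $B(\tau)$ are comparable to $\rho$. By (\ref{bounds}) there is then $b'>0$ with
\begin{eqnarray*}
A(\tau) - A(1) = \int_{\tau}^1 D = O(\rho^{-1}e^{-b'\rho \tau}).
\end{eqnarray*}
Hence $B(1)-B(\tau) = B(1)(A(\tau)-A(1))B(\tau) = O(\rho e^{-b'\rho \tau})$, and integration gives $B(1) = \rho I + O(1)$. As $Z(z, \rho I) \rightarrow 1$, it follows that $\ell A(1) \rightarrow I$. Thus the right side of (\ref{lap}) tends to $n\sigma$.
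\end{pf}

For a torsion point $z_0 \in \T$ put $p(z_0) = \Pb(z_0x \in \mathcal{L})$. If $z_0$ has order $c$ then $p(z_0) = \Pb(x \in cL)$. Fix also a point $z_* \in \C$ which is not in $\Q(i)$.

\begin{lemma}\label{lemmasize} Let $z_0$ be a torsion point and $q'>q$. There is a constant $C$, independent of $\epsilon<1$ and $\rho>1$, such that
\begin{eqnarray*}
&&(a) \ \ \ell(z) \geq \rho + \frac{p(z_0)^{1/n}}{\pi} \log \frac{1}{\epsilon} - C \ \ \ \mbox{for $|z-z_0|^2 \leq \epsilon$}, \\
&&(b) \ \ \ell(z_*) \leq \rho + \frac{q'}{\pi} \log \frac{1}{\epsilon} + C.
\end{eqnarray*}
\end{lemma}
\begin{pf} On the event $z_0x \in \mathcal{L}$, keep only the term $\gamma = z_0x$ of (\ref{heat1}). By Jensen's inequality we get, for $|z-z_0|^2 \leq \epsilon$,
\begin{eqnarray*}
Z(z, tI) \geq (\pi t)^{-n} p(z_0) e^{-C'\epsilon/t}, \ \ \ C' = \E \left[ \, |x|^2 \mid z_0x \in \mathcal{L} \, \right].
\end{eqnarray*}
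Use this in (\ref{lower}) for $t \leq 1$, and use $Z \geq 1$ for $t \geq 1$. Part (a) follows.

\medskip
For (b), we first claim that there is $\delta \in (0,1)$ with the following property. If $T$ has $d \geq 1$ eigenvalues $t_1, \hdots, t_d \leq \delta$, and the others are at least $1/\delta$, then
\begin{eqnarray}\label{separated}
Z(z_*, T) \leq \prod_{i=1}^d \frac{q'}{\pi t_i}.
\end{eqnarray}
If not, we can find a sequence of counterexamples $T_j$ as in Lemma \ref{lemmadegen}(b), with $m = n-d$. Thus $\E\, \psi_j(z_*x) > q'^d$. The $\psi_j$ are uniformly bounded by Lemma \ref{lemmadegen}(a). By Fatou's lemma, $H$ must then be rational and
\begin{eqnarray*}
\Pb(z_*x \in \mathcal{L}+H) \geq q'^d.
\end{eqnarray*}
Now the image of $\mathcal{L}$ spans a $\Q(i)$-structure on $\C^n/H$, and $z_* \notin \Q(i)$. So $z_*x \in \mathcal{L}+H$ forces $x \in H$. The sublattice $L \cap H$ has rank at most $n-d$. By (\ref{hyp}) the last probability is therefore at most $q^d$, a contradiction. This proves the claim.

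\medskip
It follows that there is a continuous function $h>0$ on $(0, \infty)$, independent of $\epsilon$ and $\rho$, such that $h(t) = q'/(\pi t)$ for small $t$, $h(t)-1$ decays exponentially for large $t$, and
\begin{eqnarray*}
Z(z_*, T) \leq \det h(T) \ \ \ \mbox{for all $T \in \mathcal{P}$}.
\end{eqnarray*}
Indeed, we require that $h(t) \geq q'/(\pi t)$ on $(0, \delta]$, that $h(t) \geq k_{tI}(0) \geq 1$ on $[1/\delta, \infty)$, and that $h$ be very large on $[\delta, 1/\delta]$. If some eigenvalue of $T$ lies in $[\delta, 1/\delta]$, the inequality holds by Lemma \ref{lemmadegen}(a). If the least eigenvalue $t$ exceeds $1/\delta$, it holds because $Z \leq k_{tI}(0)$. The remaining case is (\ref{separated}).

Along the geodesic for $z_*$ we now have
\begin{eqnarray*}
\ell(z_*) \leq (\det h(T) \det B)^{1/n} \leq \frac{1}{n} \tr (h(T)\dot{T}).
\end{eqnarray*}
The right side is the derivative of $n^{-1}\tr h_1(T)$, where $h_1' = h$. Integrating over $\tau$ gives $\ell(z_*) \leq \int_{\epsilon}^{\rho} h(t)dt$, and (b) follows.
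\end{pf}

\bigskip
We can now complete the proof of Theorem 2. Fix $\sigma'>\sigma$, $q'>q$ and distinct torsion points $z_1, \hdots, z_r$. For each small $\epsilon$ choose $\rho>1$ as in Lemma \ref{lemmalap}. Below, $O(1)$ denotes a quantity bounded independently of $\epsilon$.

The torus $\T$ has area $1$, and $\Delta \ell = 4\ell_{z\bar{z}}$. So $4\sigma' - \Delta \ell$ is a nonnegative function with integral $4\sigma'$. Let $G$ be the Green function of $\T$ with mean zero. It is bounded below, and $G(z) = (2\pi)^{-1}\log (1/|z|) + O(1)$ near $0$. If $\ell_0$ is the mean of $\ell$, then
\begin{eqnarray*}
\ell = \ell_0 + G*(4\sigma' - \Delta \ell).
\end{eqnarray*}
In particular $\ell_0 \leq \ell(z_*) + O(1)$.

Let $\ell_j$ be the mean of $\ell$ on the disc of radius $\sqrt{\epsilon}$ about $z_j$. The mean of a translate of $G$ on such a disc is at most $(4\pi)^{-1}\log (1/\epsilon) + O(1)$. Moreover, for any one translate, the mean is $O(1)$ on all but at most one of the $r$ discs. Hence
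\begin{eqnarray*}
\sum_{j=1}^r (\ell_j - \ell(z_*)) \leq \sum_{j=1}^r (\ell_j - \ell_0) + O(1) \leq \frac{\sigma'}{\pi} \log \frac{1}{\epsilon} + O(1).
\end{eqnarray*}
Insert the bounds of Lemma \ref{lemmasize}, divide by $\pi^{-1}\log (1/\epsilon)$ and let $\epsilon \rightarrow 0$. Then let $\sigma' \rightarrow \sigma$ and $q' \rightarrow q$. We obtain $\sum_j (p(z_j)^{1/n} - q) \leq \sigma$. Since the $z_j$ were arbitrary,
\begin{eqnarray}\label{torsion}
\sum_{z \in \T_{tors}} \left( p(z)^{1/n} - q \right)_+ \leq \sigma.
\end{eqnarray}
Grouping the points according to their order gives (\ref{basic}). $\hfill \Box$

\section{Proof of Theorems 1 and 3}
We begin with Theorem 1. Write $s = g/2+1$ with $g \geq 1$ an integer. Decreasing the quadratic form increases $\theta_L$, so by Lemma \ref{lemmastable}(b) we may assume that $L$ is stable. We write $\theta = \theta_L$ and $u = u_L$.

\medskip
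The plan is to apply Theorem 2 to a very wide Gaussian vector, for which the best value of $q$ is asymptotically the same as in the case of $\Z^n$. Fix $\delta>0$. By Lemma \ref{lemmauniform}, applied to the stable lattice $L^g$, for all small $y$ we have
\begin{eqnarray}\label{smally}
\theta_{E}(y) \leq (1+\delta/2)\, y^{-\rk E/2} \ \ \mbox{for all sublattices $E \subseteq L^g$}.
\end{eqnarray}
Fix such a $y$, small enough that also
\begin{eqnarray*}
q = (1+\delta)y^{g/2} < 1.
\end{eqnarray*}
Let $X = (X_1, \hdots, X_g) \in L^g$ have probabilities proportional to $e^{-\pi y|X|^2}$. For a positive integer $N$ put
\begin{eqnarray*}
x = X_1 + NX_2 + \hdots + N^{g-1}X_g.
\end{eqnarray*}
This is a Gaussian vector in $L$. Because $y^{n/2}\theta(y)$ is nondecreasing we have $\E|X_j|^2 \leq n/(2\pi y)$. The $X_j$ are independent, so as $N \rightarrow \infty$,
\begin{eqnarray}\label{variance}
\frac{1}{n}\, \E|x|^2 \leq (1+o(1)) \frac{N^{2g-2}}{2\pi y}.
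\end{eqnarray}

\begin{lemma}\label{lemmahyp} For all large enough $N$, the vector $x$ satisfies (\ref{hyp}).
\end{lemma}
\begin{pf} Choose a finite set $\mathcal{F} \subseteq L^g$ with $\Pb(X \notin \mathcal{F}) \leq (\delta/2)y^{gn/2}$. Using a basis of $L$, identify $(a_1, \hdots, a_g) \in L^g$ with the vector of polynomials $\sum a_jt^{j-1} \in \Z[t]^n$. If $N$ is large, then setting $t=N$ does not lower the $\Q(t)$-rank of any subset of $\mathcal{F}$.

Let $M \subseteq L$ have rank $m$. We may assume that $m<n$. Let $E$ be the sublattice of $L^g$ generated by those elements of $\mathcal{F}$ whose value at $N$ lies in $M$. Their $\Q(t)$-span has dimension at most $m$, so it projects injectively onto some set of $m$ coordinates. The polynomials involved have degree less than $g$, and therefore $\rk E \leq gm$. By (\ref{smally}) and the inequality $\theta(y) \geq y^{-n/2}$,
\begin{eqnarray*}
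\Pb(x \in M) \leq \frac{\theta_E(y)}{\theta(y)^g} + \frac{\delta}{2}\, y^{gn/2} \leq (1+\delta)y^{g(n-m)/2} \leq q^{n-m},
\end{eqnarray*}
as required.
\end{pf}

Introduce the function
\begin{eqnarray*}
f_{\delta}(t) = \left( \frac{u(t)}{1+\delta} - (1+\delta) \right)_+.
\end{eqnarray*}

\begin{lemma}\label{lemmasum} With $v = (v_1, \hdots, v_g)$ ranging over the primitive vectors of $\Z^g$ up to sign, we have
\begin{eqnarray*}
y^{g/2} \sum_v \sum_{k \geq 1} v_g^2 J_2(k) f_{\delta}(k^2|v|^2y) \leq \frac{1}{2\pi y}.
\end{eqnarray*}
\end{lemma}
\begin{pf} It suffices to treat a finite set of pairs $(v, k)$. Put $v(t) = \sum v_jt^{j-1}$, and take $N$ so large that no $v(N)$ vanishes. Let $\T(v, k)$ be the set of $z \in \T$ for which $v(N)z$ has order $k$. Its cardinality is
\begin{eqnarray*}
v(N)^2J_2(k) = (v_g^2 + o(1))N^{2g-2}J_2(k).
\end{eqnarray*}

Let $z \in \T(v, k)$. If $X = (kv_1a, \hdots, kv_ga)$ with $a \in L$, then $zx = kv(N)za$ lies in $\mathcal{L}$. Hence $p(z) \geq \theta(k^2|v|^2y)/\theta(y)^g$. By (\ref{smally}) we have $u(y)^g \leq (1+\delta)y^{-g/2}$, and so
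\begin{eqnarray*}
\left( p(z)^{1/n} - q \right)_+ \geq y^{g/2}f_{\delta}(k^2|v|^2y).
\end{eqnarray*}

The sets $\T(v, k)$ are almost disjoint. For fixed $v$ they are actually disjoint. If $v \not= \pm v'$, the polynomials $v(t), v'(t)$ are not proportional, so some $\Z[t]$-linear combination of them is nonzero of degree at most $g-2$. Then $\gcd(v(N), v'(N)) = O(N^{g-2})$, and $\T(v, k) \cap \T(v', k')$ has $O(N^{2g-4})$ elements.

By Lemma \ref{lemmahyp} we may apply (\ref{torsion}). Divide it by $N^{2g-2}$, use (\ref{variance}), and let $N \rightarrow \infty$. The Lemma follows.
\end{pf}

\bigskip
It remains to let $y \rightarrow 0$. For $\xi \in \R^g$ put $\psi(\xi) = \xi_g^2f_{\delta}(|\xi|^2)$, with $\psi(0)=0$. This function is continuous and has compact support, because $u(t) = O(t^{-1/2})$ as $t \rightarrow 0$ and $u(t) \rightarrow 1$ as $t \rightarrow \infty$. Every nonzero $w \in \Z^g$ is uniquely of the form $\pm kv$, and
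\begin{eqnarray*}
v_g^2J_2(k) = w_g^2\sum_{d | k} \mu(d)d^{-2}.
\end{eqnarray*}
So Lemma \ref{lemmasum} can be rewritten as
\begin{eqnarray*}
\sum_{d \geq 1} \frac{\mu(d)}{d^{g+2}} \left( (d\sqrt{y})^g \sum_{w \in \Z^g} \psi(d\sqrt{y}\, w) \right) \leq \frac{1}{\pi}.
\end{eqnarray*}
The expressions in parentheses are Riemann sums for $\int \psi$. They are bounded uniformly in $d$ and $y$, since $\psi(0)=0$. Letting $y \rightarrow 0$ gives $\int \psi \leq \zeta(g+2)/\pi$. Now let $\delta \rightarrow 0$. By monotone convergence,
\begin{eqnarray*}
\int_{\R^g} \xi_g^2 \left( u(|\xi|^2) - 1 \right) d\xi \leq \frac{\zeta(g+2)}{\pi}.
\end{eqnarray*}
In polar coordinates the left side is
\begin{eqnarray*}
\frac{\pi^{s-1}}{2\Gamma(s)} \int_0^{\infty} (u(t)-1)t^{s-1}dt,
\end{eqnarray*}
and we have arrived at (\ref{main}). For $L = \Z^n$ we have $u(t) - 1 = 2\sum_{k \geq 1} e^{-\pi k^2t}$, and termwise integration gives equality. This completes the proof of Theorem 1. $\hfill \Box$

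\bigskip
Finally, we prove Theorem 3. We use the following consequence of the main inequality of \cite{RS1}: if $\Lambda' \subseteq \Lambda$ are lattices, not necessarily of the same rank, then the covariance matrix of the discrete Gaussian on $\Lambda'$ is at most that of the discrete Gaussian on $\Lambda$. (See Proposition B.2 of \cite{CDH}.)

\medskip
Let $p_0 = \Pb(x=0)$. We may assume that $p_0<1$. The function $H \mapsto \Pb(x \in H)$ is upper semicontinuous on each real Grassmannian. Hence
\begin{eqnarray*}
\left( \Pb(x \in H)/p_0 \right)^{1/\dim H}
\end{eqnarray*}
attains a maximum $1/q>1$ at some nonzero subspace $H \subseteq \R^n$. By maximality, $M = L \cap H$ spans $H$. Comparing with the subspace $\R^n$, we see that $p_0 \geq q^n$.

Let $x'$ be $x$ conditioned on the event $x \in M$. It is the image of the discrete Gaussian on $\varphi^{-1}(M)$. So it is a Gaussian vector in the weakly stable lattice $M$, and $\E|x'|^2 \leq \sigma \rk M$ by the result just quoted. For a sublattice $M' \subseteq M$, the choice of $q$ gives
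\begin{eqnarray*}
\Pb(x' \in M') \leq \frac{p_0\, q^{-\rk M'}}{p_0\, q^{-\rk M}} = q^{\rk M - \rk M'}.
\end{eqnarray*}
Thus Theorem 2 applies to $x'$, and the term $c=1$ of (\ref{basic}) yields $1-q \leq \sigma$. Therefore $p_0 \geq q^n \geq (1-\sigma)^n$. $\hfill \Box$

\begin{thebibliography}{CDH}

\bibitem[CDH]{CDH} A. Cipriani, B. Dan and R. S. Hazra, Localisation and delocalisation of the integer-valued membrane model, arXiv:2610.41925.

\bibitem[ERS]{ERS} Y. Eisenberg, O. Regev and N. Stephens-Davidowitz, A tight reverse Minkowski inequality for the Epstein zeta function, Proc. Amer. Math. Soc., to appear.

\bibitem[Gi]{Gi} J. Ginibre, General formulation of Griffiths' inequalities, Comm. Math. Phys. {\bf 16} (1970), 310--328.

\bibitem[Gr]{Gr} D. Grayson, Reduction theory using semistability, Comment. Math. Helv. {\bf 59} (1984), 600--634.

\bibitem[Ki]{Ki} C. Kiselman, The partial Legendre transformation for plurisubharmonic functions, Invent. Math. {\bf 49} (1978), 137--148.

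\bibitem[K1]{K1} S. D. Kominers, A sharp reverse Minkowski inequality for the Gaussian mass of integral unimodular lattices through rank $32$, arXiv:2606.01347.

\bibitem[K2]{K2} S. D. Kominers, Majorization and Gaussian-mass maximality for Construction-A lattices from binary self-dual codes, arXiv:2606.03482.

\bibitem[LRR]{LRR} B. Letwin, V. Reis and T. Rothvoss, Strongly log-concave measures and lattices, arXiv:2610.29238.

\bibitem[RS1]{RS1} O. Regev and N. Stephens-Davidowitz, An inequality for Gaussians on lattices, SIAM J. Discrete Math. {\bf 31} (2017), 749--757.

\bibitem[RS2]{RS2} O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, Ann. of Math. {\bf 199} (2024), 1--49.

\bibitem[RS3]{RS3} O. Regev and N. Stephens-Davidowitz, A simple proof of a reverse Minkowski theorem for integral lattices, J. Number Theory {\bf 279} (2026), 256--266.

\bibitem[SDS]{SDS} M. Shi, X. Dai and P. Sol\'{e}, Gaussian mass inequalities for lattices, arXiv:2611.19749.

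\end{thebibliography}

\end{document}
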